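# The deformed Hermitian–Yang–Mills equation and Bridgeland stability in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a line bundle on a polarized projective manifold of any dimension. We prove that if $L$ carries a deformed Hermitian–Yang–Mills metric, of any phase, then $L^k$ is Bridgeland stable at the Kähler class $k\omega$ for all large $k$. In the supercritical range we prove the converse: the equation is solvable exactly on the interior of the asymptotically stable locus. Both results come from a bound on Harder–Narasimhan phases by the pointwise Lagrangian phase of an arbitrary curvature form.

## 1. Introduction

Let $\iota:X\hookrightarrow\mathbb P^N$ be a connected smooth complex projective variety of dimension $n\ge1$, with hyperplane class $h$ and normal bundle $\mathcal N$. Let $\omega$ be a Kähler form, and let $\alpha$ be a closed real $(1,1)$-form with eigenvalues $\mu_1,\dots,\mu_n$ relative to $\omega$. Put
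$$\Theta_\omega(\alpha)=\sum_j\operatorname{arccot}\mu_j\in(0,n\pi).$$
The *deformed Hermitian–Yang–Mills* (dHYM) equation asks that $\Theta_\omega(\alpha)$ equal a constant $\vartheta$. It is *supercritical* if $\vartheta<\pi$.

A folklore conjecture, recorded by Collins and Yau [CY, Conjecture 1.1], says that solvability is equivalent to Bridgeland stability. The expected central charge is $-\int_Xe^{-i\omega}\operatorname{ch}$. At a fixed scale this fails already on a surface [CS]. In his work on the toric Thomas–Yau conjecture, Stoppa [St1] used the invariance of the equation under $(L,\omega)\mapsto(L^k,k\omega)$. For large $k$, the numerical conditions on subvarieties become phase inequalities between objects of the derived category. We apply this idea to the Collins–Yau problem in arbitrary dimension.

### Previous results

* **Surfaces.** After [St1] and Fan [Fan], Mäkelä [Mä] settled the scaled problem: $L^k$ is stable at $k\omega$ for all large $k$, equivalently for all $k$, if and only if the weak dHYM inequalities hold on curves. His proof uses the Bogomolov inequality and the Hodge index theorem.
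* **Threefolds.** Stoppa [St2] showed that semistability implies solvability for certain line bundles and polarizations on certain toric threefolds.
* **All dimensions.** Chen's work [Che] led to a numerical criterion for the supercritical equation [CLT]. Li [Li2] constructed stability conditions on every $X$.

I know of no previous general implication, in either direction, in dimension at least three.

### Results

For $\tau=b+ia$ with $a\gg0$, let $\sigma_\tau$ be Li's stability condition on $D^b(X)$ ([Li2], [LLL+, Theorem 6.2]). We recall it in §2. Its central charge is
$$Z_\tau(F)=-\int_Xe^{-\tau h}\operatorname{ch}(F)\operatorname{td}(\mathcal N)^{-1}.$$
The Todd factor can be replaced by any other correction. Let $A^*\subset H^*(X,\mathbb Q)$ be the span of the Chern characters. Fix $\gamma\in A^*\otimes\mathbb C$ with degree zero part $1$, for example $1$, $\sqrt{\operatorname{td}X}$, or the Gamma class.

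**Proposition 1.1.** *For $a\gg0$ there is a stability condition $\sigma^\gamma_\tau$ with central charge $-\int_Xe^{-\tau h}\gamma\operatorname{ch}$, whose slicing is at distance $o(1)$ from that of $\sigma_\tau$ as $a\to\infty$.*

For threefolds with trivial canonical bundle, the charges with $\gamma=1$ and $\gamma=\sqrt{\operatorname{td}X}$ were realized in [OAI].

**Theorem A.** *Let $\omega\in h$ be any Kähler form and $\alpha$ any closed real $(1,1)$-form. Let $L_k$ be line bundles and $\tau_k=b_k+ia_k$, with $a_k\to\infty$ and $(c_1(L_k)-b_kh)/a_k\to[\alpha]$.*

1. *The extreme Harder–Narasimhan phases for $\sigma^\gamma_{\tau_k}$ satisfy*
$$1-\tfrac1\pi\max_X\Theta_\omega(\alpha)-o(1)\le\phi^-(L_k)\le\phi^+(L_k)\le1-\tfrac1\pi\min_X\Theta_\omega(\alpha)+o(1).$$
2. *If $\Theta_\omega(\alpha)$ is constant, then $L_k$ is $\sigma^\gamma_{\tau_k}$-stable for all large $k$.*

There is no restriction on the phase in Theorem A.

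**Theorem B.** *Let $L$ be a line bundle, $\tau=b+ia$ with $a>0$, and $\vartheta\in(0,\pi)$. The following are equivalent.*

1. *For some, equivalently every, Kähler form $\omega\in ah$, there is $\alpha\in c_1(L)-bh$ with $\Theta_\omega(\alpha)=\vartheta$.*
2. *For each $\tau'$ in a neighbourhood of $\tau$, the bundle $L^k$ is $\sigma^\gamma_{k\tau'}$-stable for all large $k$, and its phase at $k\tau$ tends to $1-\vartheta/\pi$.*
3. *The same holds with "semistable" in place of "stable".*

*If $\tau$ avoids a countable union of real algebraic curves, it suffices to take $\tau'=\tau$.*

This settles the large-scale form of the conjecture for supercritical line bundles on polarized manifolds. We do not prove a converse for other phases, we do not treat irrational Kähler rays, and the threshold for $k$ is not effective.

### Method

In §2, Euler's product for the sine shows that the relevant t-structures on a power of an elliptic curve are approximated by finite chains of elementary tilts. In §3 we detect each tilt by tensoring with a two-term complex. A phase inequality thus becomes a cohomology vanishing statement. This is in the spirit of Faltings [Fal] and Álvarez-Cónsul–King [AK], and the link with real-rooted polynomials comes from [Li1].

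In §4 we transplant these complexes from a flat torus to $(X,k\omega)$, by a localization of the kind used by Donaldson [Do]. This gives the phase estimate (§5), also for perturbed central charges. Perturbing in the direction of the rank then gives stability (§6).

## 2. Stability conditions on powers of an elliptic curve

We write $\mathcal P$ for slicings, $\mathbf m$ for mass, and $\operatorname{dist}(\sigma,\sigma')=\sup_F|\phi^\pm_\sigma(F)-\phi^\pm_{\sigma'}(F)|$. We use Bridgeland's deformation theorem [Br] and openness of stability freely.

Let $\langle\mathcal S\rangle$ be the smallest class containing $\mathcal S$ and closed under extensions, $[1]$ and direct summands. Each $\mathcal P(>\theta)$ is closed under these operations. Truncating a long resolution gives the following.

**(R)** On a smooth polarized variety, a bounded complex in degrees $\le0$ lies in $\langle\mathcal O(-1),\dots,\mathcal O(-j_0)\rangle$ for some $j_0$. One $j_0$ works for all of $\operatorname{Pic}^0$, as one sees by resolving the Poincaré bundle.

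### 2.1. Known results

Let $Y=E^r$, where $E$ is an elliptic curve with origin $o$. Put $\mathcal O(1)=\mathcal O_E(2o)^{\boxtimes r}$ and $H=c_1(\mathcal O(1))$. We write $m$ for multiplication by $m$ and $t_y$ for translation by $y$.

A *charge* is an element $f\in\mathbb C[\xi]/(\xi^{r+1})$, acting by $f(F)=\int_Yf(H)\operatorname{ch}F$. All our stability conditions on $Y$ have such a charge, and have the support property for $\|F\|=\max_j|\xi^j(F)|$. We use the following results.

* **(F1)** Line bundles and skyscraper sheaves are stable, and the latter have a common phase [FLZ, §2]. Translations and $\operatorname{Pic}^0(Y)$ preserve every slicing [Po, §3.5].
* **(F2)** A stability condition is determined by its charge and the phase of points [LMPSZ, Theorem 1.1].
* **(F3)** $\phi^\pm(F(1))\ge\phi^\pm(F)$ [Li2, Lemma 2.3].
* **(F4)** For every $\sigma$ and $m\ge1$ there is a stability condition $\sigma^{[m]}$ with charge $f(m^2\xi)$ and $\phi^\pm_{\sigma^{[m]}}(F)=\phi^\pm_\sigma(m_*F)$ [Li2, Lemma 5.3].
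* **(F5)** There is a continuous family $\sigma^Y_\tau$, for $\operatorname{Im}\tau>0$, with charge $-e^{-\tau\xi}$ and points of phase $1$ [Liu, LMPSZ, LLL+].

Let $\pi:E^N\to\mathbb P^N$ be the quotient by $(\mathbb Z/2)^N\rtimes S_N$. Then $\pi^*\mathcal O(1)=\mathcal O(1)$. Put $\Psi=\pi^*\iota_*$. Li's stability condition on $X$ is characterized by
$$\phi^\pm_{\sigma_\tau}(F)=\phi^\pm_{\sigma_\tau^{E^N}}(\Psi F).$$

A line bundle $\mathcal M$ on $Y$ whose constant curvature form has eigenvalues $\mu_j$ relative to $H$ has $\sigma^Y_\tau$-phase
$$1-\frac1\pi\sum_j\operatorname{arccot}\frac{\mu_j-b}{a}.\tag{2.1}$$
Indeed, this holds up to an even integer independent of $\tau$. Nonzero maps $\mathcal M\to\mathcal O_y$ and $\mathcal O_y\to\mathcal M[r]$ confine the phase to $[1-r,1]$. Letting $b\to\pm\infty$ shows that the integer is zero.

Rescaling $\sigma\mapsto\sigma^{[m]}$ does not increase distances. Since $m_*\mathcal O$ is a sum of torsion line bundles, $\phi^\pm_{\sigma^{[m]}}(m^*F)=\phi^\pm_\sigma(F)$.

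For small real $t$, let $\sigma\{t\}$ be the deformation of $\sigma$ with charge $e^{t\xi}f$. If $m^2t\in\mathbb Z$, then (F2) gives
$$\phi^\pm_{\sigma\{t\}^{[m]}}(F)=\phi^\pm_{\sigma^{[m]}}(F(m^2t)).\tag{2.2}$$
So a fixed twist changes $\sigma^{[m]}$-phases by $o(1)$ as $m\to\infty$, uniformly in $F$. By (F3) and continuity, $\phi^\pm_{\sigma\{t\}}(F)$ is nondecreasing in $t$.

Put $f_0=-e^{-i\xi}$. For $f$ near $f_0$, let $\sigma_f$ be the deformation of $\sigma^Y_i$ with charge $f$.

### 2.2. Four lemmas

**Lemma 2.1.** *There is a linear operator $T$ on charges, defined over $\mathbb R$, such that $Tf_0=if_0$ and the following holds. For every stability condition with charge $f$ and every stable $G$,*
$$\operatorname{Im}\frac{(\xi f)(G)}{f(G)}\ge0,\qquad\operatorname{Im}\frac{(Tf)(G)}{f(G)}\ge0.$$

*Proof.* The first inequality says that the phase of $G$ for $\sigma\{t\}$ has nonnegative derivative at $t=0$.

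Identify $f$ with the polynomial $P_f(t)=\int_Yf(H)e^{tH}$, so that $\xi$ acts as $\partial_t$. Let $\Phi$ be the Fourier–Mukai autoequivalence given by the product principal polarization [Mu]. For $t\ne0$ we have $\operatorname{ch}\Phi(\mathcal O(t))=(2t)^re^{-H/(4t)}$, and $\chi(\mathcal O(t)\otimes\Phi F)=\chi(\Phi(\mathcal O(t))\otimes F)$. Hence $Jf=f\circ\Phi$ is again a charge, and $P_{Jf}(t)=(2t)^rP_f(-1/(4t))$.

Transporting the stability condition by $\Phi$ gives the first inequality with $\xi$ replaced by $J^{-1}\xi J=4(t^2\partial_t-rt)$. So $T=\frac1r\big((1+t^2)\partial_t-rt\big)$ satisfies the second inequality. Finally, $P_{f_0}$ is a multiple of $(t-i)^r$, which gives $Tf_0=if_0$. ∎

**Lemma 2.2.** *If $S\in\mathcal P(>0)$, there is $S^\sharp\in\mathcal P(>0)$ with $t_y^*S\in\langle S^\sharp\rangle$ for all $y$.*

*Proof.* By applying $\Phi$, it suffices to prove this with twists by $P\in\operatorname{Pic}^0(Y)$ in place of translations. The object $S\otimes P$ is a summand of $m_*(m^*S\otimes m^*P)$. By (R) we may take $S^\sharp=\bigoplus_{j=1}^{j_0}m_*\big((m^*S)(-j)\big)$. By (2.2) this lies in $\mathcal P(>0)$ for large $m$. ∎

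In the next two lemmas, $\sigma$ has heart $\mathcal A=\mathcal P(0,1]$ and charge $f=q+ip$, where $q$ is real and $p$ is rational.

**Lemma 2.3.** *Let $g$ be a charge and $c>0$. Suppose $\operatorname{Im}(g(G)/f(G))\ge c$ for all stable $G$ with phase within $c$ of an integer. Then $(\operatorname{Im}g+ip,\mathcal A)$ is a stability condition.*

*Proof.* Put $q'=\operatorname{Im}g$. The hypothesis and the support property give constants $c',C>0$ such that
$$\pm q'(G)\ge c'\|G\|-Cp(G)\tag{2.3}$$
for all stable $G\in\mathcal A$ with $\pm q(G)\ge0$. Summing over stable factors, (2.3) holds on $\mathcal P(0,\frac12]$ with the plus sign, and on $\mathcal P(\frac12,1]$ with the minus sign. In particular $q'+ip$ is a stability function.

Since $p$ is discrete and $\mathcal P(1)$ has finite length, $\mathcal A$ is noetherian. So Harder–Narasimhan filtrations exist [MS, Proposition 4.10].

Let $F\in\mathcal A$ be semistable for $q'+ip$. Write $0\to F'\to F\to F''\to0$ with $F'\in\mathcal P(\frac12,1]$ and $F''\in\mathcal P(0,\frac12]$. Semistability excludes $q'(F')<0<q'(F'')$, so $q'(F'')-q'(F')\le|q'(F)|$. Now (2.3) gives $c'\|F\|\le|q'(F)|+Cp(F)$, which is the support property. ∎

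**Lemma 2.4.** *Suppose $p$ has nonzero constant term.*

1. *For all small $\delta>0$, the pair $(e^{\delta\xi}p+ip,\mathcal A)$ is a stability condition.*
2. *If $\phi^-_{\sigma\{-t\}}(F)\ge0$ for some small $t>0$, then $\phi^-_\sigma(F)>0$.*

*Proof.* (1) Let $G$ be stable of phase $\phi$. Put $p_\phi=\operatorname{Im}(e^{-i\pi\phi}f)$ and $y(t)=(e^{t\xi}p_\phi)(G)$. For $0\le t\le\delta$, the stable factors of $G$ for $\sigma\{t\}$ have masses $m_j$ and phases $\phi+\psi_j/\pi$ with $0\le\psi_j\le\pi/4$. Thus
$$y(t)=\sum m_j\sin\psi_j\ge0,\qquad y'(t)=\sum m_j\operatorname{Im}(e^{i\psi_j}w_j),$$
where $w_j$ is the first ratio of Lemma 2.1 for the $j$-th factor. We have $\operatorname{Im}w_j\ge0$, and $|w_j|\le C$ by the support property. Hence $y'\ge-Cy$, so $\max_{[0,\delta]}y\le e^{C\delta}y(\delta)$.

For $\phi$ near an integer, $p_\phi$ is a unit with bounded inverse. The elements $e^{t\xi}$ with $0\le t\le\delta$ span all real charges. Therefore $\|G\|\le C'y(\delta)$, and Lemma 2.3 applies to $g=e^{\delta\xi}f$.

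(2) Otherwise, by monotonicity, there is a nonzero map from $F$ to a stable object $Q$ of phase $0$. For small $s>0$, the object $Q$ is $\sigma\{-s\}$-stable of phase at most $0$. This phase is also at least $\phi^-_{\sigma\{-s\}}(F)\ge0$. So $(e^{-s\xi}p)(Q)=0$ for all small $s>0$. This gives $\|Q\|=0$, which is impossible. ∎

### 2.3. Chains of tilts

Let $\sigma$ be as in Lemma 2.4. Take a rational $\delta>0$ so small that part (1) holds and $\operatorname{dist}(\sigma,\sigma\{\delta\})<\frac14$. Take a positive rational $\lambda\ne1$. Multiply the charge of $(e^{\delta\xi}p+ip,\mathcal A)$ by $\lambda-i$, lowering all phases by $\frac1\pi\operatorname{arccot}\lambda$. The result $\sigma'$ has imaginary part
$$p'=(\lambda-e^{\delta\xi})p,$$
which is again rational with nonzero constant term.

We call $\sigma\rightsquigarrow\sigma'$ a *step of type $(\delta,\lambda)$*. We call its rescaling by $m$ a step of type $(m^2\delta,\lambda)$. Writing $\mathcal H^j$ for cohomology with respect to $\mathcal A$, we have
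$$\mathcal P'(>0)=\{F\in\mathcal P(>0):\ p'(Q)>0\text{ for all nonzero quotients }Q\text{ of }\mathcal H^0F\}.\tag{2.4}$$

We will need two varieties $Y_1,Y_2$ of the above form. We take charges modulo $\xi^{r+1}$, where $r$ is the larger dimension, and use them on both.

**Proposition 2.5.** *There is a neighbourhood $\mathcal U$ of $f_0$ with the following property. Let $f\in\mathcal U$ and $\theta\in\mathbb R$. There are a charge $f'$ arbitrarily close to $f$, an arbitrarily small $\epsilon>0$, an integer $s$, and chains of steps $\sigma_0\rightsquigarrow\dots\rightsquigarrow\sigma_K$ on $Y_1$ and $Y_2$, with the same types $(\delta_j,\lambda_j)$, such that on both varieties*
$$\mathcal P_0(>0)=\mathcal P^Y_{i\epsilon}(>\tfrac12),\qquad\mathcal P_K(>0)=\mathcal P_{f'}(>\theta)[s].$$

*Proof.* Put $g=e^{-i\pi\theta}f$ and $g_0=e^{-i\pi\theta}f_0$. Then $\operatorname{Im}g_0=\sin(\pi\theta+\xi)$. By Euler's product, this equals $u\cdot w$, where $w$ is a polynomial of degree $r$ with simple real roots, and $u$ is a unit that is a limit of real-rooted polynomials.

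Every nearby real charge is $u\cdot\tilde w$, with $\tilde w$ of degree $r$ and close to $w$, hence real-rooted. So $\operatorname{Im}g$ is a limit of polynomials $c\prod_j(\varrho_j-\xi)$ with $c,\varrho_j\in\mathbb Q\setminus\{0\}$. By periodicity and compactness, one $\mathcal U$ works for all $\theta$.

Fix such a polynomial close to $\operatorname{Im}g$. For small rational $\epsilon$, let $\sigma_0$ be $\sigma^Y_{i\epsilon}$ with phases lowered by $\frac12$. Its imaginary part is $\cos\epsilon\xi$. Perform steps with $\lambda_j=1+\delta_j\varrho_j$, choosing each $\delta_j$ in turn small enough for both varieties. After a shift and multiplication by a positive scalar, the last stability condition has a heart $\mathcal A$ and a charge $q+ip$ with
$$p=c\cos(\epsilon\xi)\prod_j\frac{\lambda_j-e^{\delta_j\xi}}{\delta_j}.$$
This is as close to $\operatorname{Im}g$ as we wish. Put $f'=e^{i\pi\theta}(\operatorname{Re}g+ip)$.

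We identify $\mathcal A$ on each variety separately. Apply Lemma 2.3 to $(T+i\eta)(q+ip)$ with small $\eta>0$, using Lemma 2.1. It shows that $(Tp+\eta q+ip,\mathcal A)$ is a stability condition. Since $T\operatorname{Im}g_0=\operatorname{Re}g_0$, its charge is $e^{-i\pi\theta}f''$ with $f''$ near $f_0$. By (F2), $\mathcal A$ is a shift of $\mathcal P_{f''}(\theta,\theta+1]$.

Two stability conditions at distance less than $\frac18$ with the same imaginary part $p$ have the same $\mathcal P(>0)$. Indeed, suppose $F$ is semistable of positive phase for the first, and has a nonzero truncation $Q$ to phases $\le0$ for the second. Then $p(Q)\le0$. But $Q$ is a quotient of $F$ in the heart $\mathcal P(-\frac12,\frac12]$ of the first, so $p(Q)>0$.

For small $\mathcal U$ we conclude that $\mathcal P_{f''}(>\theta)=\mathcal P_{f'}(>\theta)$. The integer $s$ is determined by the phases of points. These agree on $Y_1$ and $Y_2$ at every step, and also for $\sigma_{f'}$. ∎

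## 3. A cohomological criterion

A *Kronecker map* of degree $d$ on $Y$ is a map $\varphi:U\to V(d)$, where $U$ and $V$ are sums of torsion line bundles, of ranks $u$ and $v>0$. Its *ratio* is $u/v$. Let $G_\varphi$ be the complex $[U\to V(d)]$ in degrees $0,1$, and put $G_\varphi^+=G_\varphi\oplus\mathcal O$.

**Theorem 3.1.** *Let $\sigma\rightsquigarrow\sigma'$ be a step of type $(d,\lambda)$ with $d\in\mathbb Z$. Then $S\in\mathcal P'(>0)$ if and only if $S\otimes G^+_\varphi\in\mathcal P(>0)$ for some Kronecker map $\varphi$ of degree $d$ and ratio less than $\lambda$.*

Scale the charge $q+ip$ of $\sigma$ so that $p$ takes integer values. Twisting by $\mathcal O(d)$ raises $\phi^\pm$ by an amount in $[0,\frac14]$. So we have right exact functors on $\mathcal A$,
$$W(S)=\mathcal H^0(S(d)),\qquad C_\varphi(S)=\operatorname{coker}\big(\varphi_S:S\otimes U\to W(S)\otimes V\big).$$
For $F\in\mathcal P(>0)$,
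$$\mathcal H^1(F\otimes G_\varphi)=C_\varphi(\mathcal H^0F),\qquad\mathcal H^{>1}(F\otimes G_\varphi)=0.\tag{3.1}$$
The Serre quotient $\bar{\mathcal A}=\mathcal A/\mathcal P(1)$ has finite length, and $p\ge1$ on its nonzero objects. We record three facts.

**(K1)** *For $S\in\mathcal A$, we have $W(S)=Q(d)$ for a quotient $Q$ of $S$.*

Untwisting the truncation triangle of $S(d)$ gives a triangle $K\to S\to Q$ with $K\in\mathcal P(>0)$ and $Q\in\mathcal P(\le1)$. The triangle then forces $K,Q\in\mathcal A$.

**(K2)** *For each $c>0$ there is a sum $\Gamma$ of torsion line bundles with the following property. For $K\in\mathcal P[c,1]$ and torsion line bundles $P,P'$, the object $W(K)\otimes P'$ is generated by the images of $K\otimes P\otimes\Gamma$ under the maps induced by $\operatorname{Hom}(P\otimes\Gamma,P'(d))$.*

Choose a surjection $\mathcal O^j\to\mathcal O(1)$ with kernel $M$. By (R) and (2.2), for large $\ell$ every $F\in\mathcal P^{[\ell]}(\ge c)$ satisfies $F\otimes M\in\mathcal P^{[\ell]}(>0)$. So $F^j\to F(1)$ is surjective on $\mathcal H^0$. By (F3) we can iterate. This gives a map from a trivial bundle to $\mathcal O(\ell^2d)$ which is surjective on $\mathcal H^0$ after tensoring with $\ell^*K$.

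Apply the t-exact functor $\ell_*$, and project $\ell_*\ell^*\mathcal O(d)$ onto its summand $\mathcal O(d)$. This proves the claim for $P=P'$, with $\Gamma=\ell_*\mathcal O$. The general case follows because $P^{-1}\otimes P'(d)$ is a translate of $\mathcal O(d)$.

**(K3)** *For $\varphi,\psi:A\to B$ in $\bar{\mathcal A}$, we have $p(\operatorname{coker}(\varphi+t\psi))\le p(\operatorname{coker}\varphi)$ for all but finitely many $t\in\mathbb C$.*

This is the classical argument for matrix pencils. If $\varphi$ is injective, the kernels of the maps $\varphi+t\psi$ are independent, like eigenspaces, so almost all of them vanish. Otherwise let $K=\ker\varphi$ and pass to $A/K\to B/\psi(K)$. This preserves the cokernels for $t\ne0$ and can only shrink the cokernel for $t=0$. Now induct on $p(A)$.

**Lemma 3.2.** *Let $\lambda_0>0$. Let $S\in\mathcal A$ satisfy $p(Q(d))\le\lambda_0p(Q)$ for all its quotients $Q$. For every $\lambda'>\lambda_0$ there is a Kronecker map $\varphi$ of ratio less than $\lambda'$ with $p(C_\varphi(S))=0$.*

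*Proof.* We induct on $p(S)$. By (K1), $p(W(S))\le\lambda_0p(S)$, which settles the case $p(S)=0$.

Fix a rational $\lambda_1\in(\lambda_0,\lambda')$. Let $e$ be the infimum of $p(C_\varphi(S))/v$ over Kronecker maps of ratio $\lambda_1$. It suffices to prove $e=0$. Indeed, by (K2) applied to $S$, we can lower a nonzero $p(C_\varphi(S))$ by adding one copy of a fixed $\Gamma$ to $U$. If $p(C_\varphi(S))/v$ is small enough, we reach zero while the ratio is still less than $\lambda'$.

Let $\eta>0$, and choose $\varphi$ of ratio $\lambda_1$ with $p(C_\varphi(S))<(e+\eta)v$. The constants $C,C',c,c_1$ below do not depend on $\eta$ or $\varphi$.

*Step 1: the kernel has many good pieces.* Write $U=\bigoplus_{j=1}^uP_j$ and $K=\ker\varphi_S$. The partial sums of $U$ induce a filtration of $K$ with factors $K_j\otimes P_j$, where $K_j\subset S$. We have
$$p(K)\ge up(S)-vp(W(S))\ge(\lambda_1-\lambda_0)v.$$
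By the Harder–Narasimhan polygon, $q\ge-\mathbf m(F)$ on subobjects of any $F\in\mathcal A$, and $q\le\mathbf m(F)$ on its quotients. Hence
$$q(K)=uq(S)-vq(W(S))+q(C_\varphi(S))\le Cv.$$
For $0<c<\frac12$, let $K_j'\subset K_j$ be the Harder–Narasimhan truncation to phases $\ge c$. Then $\sum q(K_j/K_j')\le Cv+u\,\mathbf m(S)=C'v$. It follows that $\sum p(K_j/K'_j)\le C'v\tan\pi c$.

Fix $c$ so small that this forces $\sum p(K_j')\ge(\lambda_1-\lambda_0)v/2$. Call $j$ *good* if $p(K_j')>0$. Since $p(K_j')\le p(S)$, there are at least $c_1v$ good indices, with $c_1>0$. Let $\Gamma$ be given by (K2) for $c$, and let $g$ be its rank.

*Step 2: an auxiliary map.* We claim that there is a Kronecker map $\psi:U_1\to V_1(d)$ of ratio $\lambda_1$, with $v_1=\operatorname{rk}V_1$ divisible by $gv$, such that
$$p(C_\psi(S))<(e+\eta)v_1,\qquad p(C_\psi(S/K_j'))=0\ \text{ for all good }j.$$
By induction, each of these finitely many conditions is satisfied by some map of ratio at most $\lambda_1$. The conditions are preserved by taking direct sums, twisting by torsion line bundles, and adding summands to the source.

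Tensor each map with the sum of all elements of a large finite subgroup of $\operatorname{Pic}^0(Y)$, take multiples, and enlarge the sources. We may then assume that all the maps have the same source and target, and ratio $\lambda_1$. By repeated use of (K3), a linear combination of them satisfies all the conditions. This proves the claim.

By right exactness, $W(K_j')\otimes V_1\to C_\psi(S)$ is surjective in $\bar{\mathcal A}$ for each good $j$.

*Step 3: improvement.* Write $v_1=sgv$ and put $\varphi'=(\varphi\otimes\Gamma)^{\oplus s}$. Consider Kronecker maps
$$\Xi=\begin{pmatrix}\psi&\beta\\0&\varphi'\end{pmatrix}.$$
They have ratio $\lambda_1$ and target rank $2v_1$. The snake lemma gives an exact sequence
$$\ker\varphi'_S\xrightarrow{\ \beta\ }C_\psi(S)\to C_\Xi(S)\to C_{\varphi'}(S)\to0.$$

The source of $\varphi'$ is a sum of blocks $P_j\otimes\Gamma$, ordered copy by copy. Let $F_\nu$ be the part of $\ker\varphi'_S$ lying in the first $\nu$ blocks. Then $F_\nu/F_{\nu-1}=K_j\otimes P_j\otimes\Gamma$, where $j$ is the index of the $\nu$-th block.

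We choose the components $\beta_\nu$ of $\beta$ in order. The object $D_\nu=C_\psi(S)/\beta(F_\nu)$ of $\bar{\mathcal A}$ depends only on $\beta_1,\dots,\beta_\nu$. Suppose $j$ is good and $D_{\nu-1}\ne0$. The map $F_\nu\to D_{\nu-1}$ is an affine function of $\beta_\nu$. It is nonconstant by Step 2 and (K2). So we can choose $\beta_\nu$ to make it nonzero, and then $p(D_\nu)\le p(D_{\nu-1})-1$.

There are at least $sc_1v=c_1v_1/g$ good blocks. Therefore
$$2e\le\frac{p(C_\Xi(S))}{v_1}\le e+\eta+\max(0,\ e+\eta-c_1/g).$$
Letting $\eta\to0$ gives $e=0$. ∎

*Proof of Theorem 3.1.* Suppose $S\otimes G_\varphi^+\in\mathcal P(>0)$. Then $S\in\mathcal P(>0)$. By (3.1), $C_\varphi(Q)=0$ for every quotient $Q$ of $\mathcal H^0S$. Hence
$$p(Q(d))\le p(W(Q))\le\tfrac uv\,p(Q).$$
This gives $p'(Q)>0$ when $p(Q)>0$. When $p(Q)=0$ and $Q\ne0$, Lemma 2.4(1) gives $p(Q(d))<0$, so again $p'(Q)>0$. Now apply (2.4).

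Conversely, let $S\in\mathcal P'(>0)$, and put $B=\ell_*\mathcal O(-1)$. By (2.2), $\phi^-_\sigma(F\otimes B)=\phi^-_{\sigma\{-1/\ell^2\}}(F)$, and likewise for $\sigma'$. So $S\otimes B\in\mathcal P'(>0)$ for large $\ell$.

The Harder–Narasimhan filtration for the charge $e^{d\xi}p+ip$ shows that $\mathcal H^0(S\otimes B)$ satisfies the hypothesis of Lemma 3.2 for some $\lambda_0<\lambda$. That lemma and (3.1) give $\varphi$ of ratio less than $\lambda$ with $S\otimes B\otimes G_\varphi\in\mathcal P(\ge0)$. By Lemma 2.4(2), $S\otimes G_\varphi\in\mathcal P(>0)$. Also $S\in\mathcal P(>0)$ by (2.4). ∎

**Corollary 3.3.** *Let $\sigma_0\rightsquigarrow\dots\rightsquigarrow\sigma_K$ be a chain with types $(\delta_j,\lambda_j)$. Consider integers $m$ with all $m^2\delta_j\in\mathbb Z$, and maps $\varphi_j:\mathcal O^{u_j}\to\mathcal O(m^2\delta_j)^{v_j}$ of ratio less than $\lambda_j$.*

1. *If $F\otimes\bigotimes_jG^+_{\varphi_j}\in\mathcal P_0^{[m]}(>0)$, then $F\in\mathcal P_K^{[m]}(>0)$.*
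2. *If $S\in\mathcal P_K(>0)$, then for all sufficiently divisible $m$ there are such maps with $m^*S\otimes\bigotimes_jt_{y_j}^*G^+_{\varphi_j}\in\mathcal P^{[m]}_0(>0)$ for all $y_j\in Y$.*

*Proof.* For (1), apply Theorem 3.1 repeatedly.

For (2), rescale so that all $\delta_j$ are integers. Put $S_K=S$. By Lemma 2.2 and Theorem 3.1, choose Kronecker maps successively so that $S_j:=S_{j+1}^\sharp\otimes G^+_{\varphi_j}$ lies in $\mathcal P_j(>0)$. Then
$$t_y^*S_{j+1}\otimes t_{y'}^*G_{\varphi_j}^+\in\langle t_{y'}^*S_j\rangle\quad\text{for all }y,y'.$$
Hence $S\otimes\bigotimes_jt^*_{y_j}G^+_{\varphi_j}\in\langle t_{y_0}^*S_0\rangle\subset\mathcal P_0(>0)$. Finally, pull back by a multiplication map that trivializes the torsion line bundles involved. ∎

## 4. Transplanting from a flat torus

Fix a Kähler form $\omega\in h$. Curvature forms are normalized to represent $c_1$. Let $Y=\mathbb C^r/\mathbb Z[i]^r$, with the constant Kähler form $\omega_0\in H$.

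For $r$ large, local unitary frames and a partition of unity give complex-linear isometric embeddings $e_x:T_xX\to\mathbb C^r$ depending smoothly on $x$. For $y\in Y$, define $e_{x,y}:T_xX\to Y$ by $z\mapsto y+e_x(z)$.

**Proposition 4.1.** *Let $\varphi_j:\mathcal O^{u_j}\to\mathcal O(d_j)^{v_j}$ be finitely many maps on $Y$, with $d_j>0$ and ratio less than $\lambda_j$. Let $s\in\mathbb Z$, and let $\beta$ be a closed real $(1,1)$-form on $X$. Suppose that for each $x\in X$ there is a line bundle $\mathcal M$ on $Y$, with constant curvature $M$, such that $e_x^*M<\beta_x$ and*
$$H^{>0}\Big(Y,\ \mathcal M[s]\otimes P\otimes\bigotimes_jt_{y_j}^*G^+_{\varphi_j}\Big)=0\quad\text{for all }P\in\operatorname{Pic}^0(Y),\ y_j\in Y.$$
*Then for large integers $l$ there are maps $\varphi_{j,l}:\mathcal O_X^{u_j'}\to\mathcal O_X(l^2d_j)^{v_j'}$ of ratio less than $\lambda_j$ with the following property. If $l_k\to\infty$ and $N_k$ are line bundles with $c_1(N_k)/l_k^2\to[\beta]$, then for large $k$*
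$$H^{>0}\Big(X,\ N_k[s]\otimes\bigotimes_jG^+_{\varphi_{j,l_k}}\Big)=0.$$

### 4.1. Blow-up limits

Give $X$ the metric $l^2\omega$, and give $\mathcal O_X(1)$ a metric of curvature $\omega$. For a constant real $(1,1)$-form $\mu$ on $T_xX$, let $B(\mu)$ be the trivial line bundle with the Gaussian metric of curvature $\mu$.

Let $x_l\to x$. Choose convergent holomorphic charts centred at $x_l$, and dilate them by $l$. The metrics converge to the flat metric on $T_xX$.

Consider Hermitian line bundles with curvatures $\beta_l$, where $\beta_l/l^2\to\beta$ smoothly. Remove the pluriharmonic part of the 2-jet of the local weight at $x_l$. This gives holomorphic frames in which the bundles converge in $C^\infty_{\rm loc}$ to $B(\beta_x)$. Along a subsequence, two choices of frames with this limit differ in the limit by a constant of modulus one. Uniformly bounded holomorphic sections subconverge to bounded holomorphic sections.

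Now let $\mathcal E_l$ be complexes of a fixed shape, whose terms are orthogonal sums of such line bundles and whose differentials are uniformly bounded. We call their subsequential limits *blow-up limits*. Write $D$ for the total Dolbeault differential and $\Box=DD^*+D^*D$. On $T_xX$, write $H^*_{(2)}$ for the unreduced cohomology of the complex of forms $w$ with $w,Dw\in L^2$.

**Lemma 4.2.** *Suppose $H^{>0}_{(2)}=0$ for every blow-up limit. Then there is $C$ such that $\|w\|_\infty\le C\|\Box w\|_\infty$ for large $l$ and all $w$ of positive total degree. In particular $H^{>0}(X,\mathcal E_l)=0$ for large $l$.*

*Proof.* Otherwise there are forms $w_l$ of a fixed positive degree with $\|w_l\|_\infty=|w_l(x_l)|=1$ and $\|\Box w_l\|_\infty\to0$. By interior elliptic estimates, they subconverge to a bounded $w\ne0$ with $\Box w=0$ on a blow-up limit.

By exactness, $D$ has closed range in all positive degrees, and there are no $L^2$ harmonic forms there. So $\|w'\|_2\le C\|\Box w'\|_2$ for compactly supported $w'$ of positive degree.

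Apply this to $\chi w$, where $\chi=1$ on the ball $B_{R+1}$ and $\chi$ is supported in $B_{R+2}$. The limit differentials have bounded covariant derivatives by Cauchy's estimates, so interior estimates are uniform. We obtain
$$\|w\|_{L^2(B_R)}\le C'\|w\|_{L^2(B_{R+3}\setminus B_R)}\quad\text{for all }R.$$
So $\|w\|_{L^2(B_R)}$ grows exponentially, contradicting boundedness. ∎

By Hörmander's estimate, $H_{(2)}^{>0}(B(\mu))=0$ when $\mu>0$. So the lemma applies to $\mathcal O_X(l^2d)$ for $d>0$. With the interior gradient estimate, it shows that a smooth section $\psi$ differs from the holomorphic section $\psi-\bar\partial^*\Box^{-1}\bar\partial\psi$ by at most $C\|\bar\partial\psi\|_\infty$ in the sup norm.

### 4.2. Patching

Let $\varphi:\mathcal O^u\to\mathcal O(d)^v$ be a map on $Y$ with $d>0$. A *model of $\varphi$ at $x$* is a matrix $e_{x,y}^*\varphi$, read through any holomorphic isometry $e_{x,y}^*\mathcal O(d)\cong B(d\omega_x)$. As $x$, $y$ and the isometry vary, the models form a compact family in $C^\infty_{\rm loc}$. They are permuted by the translations of $T_xX$, lifted to holomorphic isometries of $B(d\omega_x)$.

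**Lemma 4.3.** *Suppose $u/v<\lambda$. There are integers $J\le J'$ with $J'u<\lambda Jv$, and uniformly bounded holomorphic maps $\varphi_l:\mathcal O_X^{J'u}\to\mathcal O_X(l^2d)^{Jv}$, with the following property. For every blow-up limit $\varphi_\infty$ at $x$ there is a constant injection $\mathbb C^{Ju}\to\mathbb C^{J'u}$ whose composite with $\varphi_\infty$ is a direct sum of $J$ models at $x$.*

*Proof.* We patch models together along $J$ shifted grids, and then merge columns.

Embed $X$ smoothly in some $\mathbb R^\kappa$. Choose $J$ so large that $J'=J+\kappa2^\kappa$ satisfies $J'u<\lambda Jv$. Let $\chi:\mathbb R^\kappa\to[0,1]$ be smooth, equal to $1$ on $[0,1]^\kappa$, and supported in $(-\frac1{4J},1+\frac1{4J})^\kappa$. For $1\le c\le J$ and $\nu\in\mathbb Z^\kappa$, put
$$\chi_{c,\nu}(x)=\chi\big(l^{3/4}x-\nu-\tfrac cJ(1,\dots,1)\big).$$

Each support has $\omega$-diameter $O(l^{-3/4})$. For each nonempty support, choose a point in it and a chart centred there. The bundle $\mathcal O_X(l^2d)$ has a frame whose weight differs from the Gaussian weight by $O(l^2\cdot l^{-9/4})=o(1)$ near the support. Use the dilated chart and this frame to transplant a model at the chosen point. We get a uniformly bounded holomorphic matrix $\varphi_{c,\nu}$ near the support.

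Every blow-up limit of these matrices, at points in or near their supports, is a model. Indeed, the change between the two dilated charts differs from a translation by $o(1)$ on bounded sets, and the models form a compact family invariant under translations.

Let $I=\{1,\dots,J\}\times(\mathbb Z/2)^\kappa$. For $(c,\bar\nu)\in I$, put
$$\psi_{c,\bar\nu}=\sum_{\nu\equiv\bar\nu\bmod2}\chi_{c,\nu}\,\varphi_{c,\nu}.$$
The summands have disjoint supports, and $\|\bar\partial\psi_{c,\bar\nu}\|_\infty=O(l^{-1/4})$. By the remark after Lemma 4.2, a correction of size $o(1)$ makes $\psi_{c,\bar\nu}$ holomorphic.

In a blow-up limit, after passing to a subsequence, each $\psi_{c,\bar\nu}$ becomes a constant times a model. Call $(c,\bar\nu)$ *active* if the constant is nonzero. Each $c$ has at least one active index. It has more than one only if some coordinate of $l^{3/4}x_l$ is, in the limit, within $\frac1{4J}$ of $\frac cJ+\mathbb Z$. This happens for at most $\kappa$ values of $c$. So at most $J'$ indices are active.

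Assemble the $\psi_{c,\bar\nu}$ into a map
$$\psi:\mathcal O^u\otimes\mathbb C^I\to\mathcal O(l^2d)^v\otimes\mathbb C^J,$$
in which the summand $(c,\bar\nu)$ maps to the summand $c$. Fix a Vandermonde matrix $A:\mathbb C^{J'}\to\mathbb C^I$, so that any set of at most $J'$ rows is independent. Put $\varphi_l=\psi\circ(1\otimes A)$.

In a given limit, $A$ surjects onto the active coordinates. For each $c$, choose an active $(c,\bar\nu)$, and a vector in $\mathbb C^{J'}$ whose image has this as its only nonzero active coordinate. Suitably scaled, these $J$ vectors give the required injection. ∎

*Proof of Proposition 4.1.* Let $\varphi_{j,l}$ be given by Lemma 4.3. Give $N_k$ metrics whose curvatures, divided by $l_k^2$, converge smoothly to $\beta$. By Lemma 4.2 it suffices to prove $H_{(2)}^{>0}=0$ for every blow-up limit, say at $x$.

The limit of $G_{\varphi_{j,l}}$ has a subcomplex that is a sum of complexes $e_{x,y}^*G_{\varphi_j}$. The quotient is a trivial bundle in degree $0$, and the inclusion is split termwise by constant matrices. So the limit of the whole tensor product has a finite filtration, split termwise by constant matrices, whose factors are summands of complexes
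$$B(\mu)\otimes e_{x,0}^*\mathcal T,\qquad\mu=\beta_x-e_x^*M>0,\qquad\mathcal T=\mathcal M[s]\otimes\bigotimes_jt_{y_j}^*G^+_{\varphi_j}.$$

Exact sequences of vector bundles on $Y$ have smooth splittings, which are bounded with their derivatives. Hence $\mathcal T\mapsto H^*_{(2)}(B(\mu)\otimes e_{x,0}^*\mathcal T)$ is a cohomological functor on $D^b(Y)$.

By the hypothesis and base change, $\Phi\mathcal T$ lies in degrees $\le0$. By (R), $\mathcal T\in\langle\Phi^{-1}\mathcal O(-j):j>0\rangle$. Each $\Phi^{-1}\mathcal O(-j)$ is a vector bundle in degree $0$ whose pullback by an isogeny is a sum of ample line bundles [Mu, Proposition 3.11]. The map $e_{x,0}$ lifts through this isogeny. Hörmander's estimate gives the vanishing for these bundles, and hence for $\mathcal T$. ∎

## 5. The phase estimate

Take $Y_1=E^N$, the target of $\Psi$, and $Y_2=\mathbb C^r/\mathbb Z[i]^r$ as in §4, with $r\ge N$.

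For a Hermitian form $A$ on a Hermitian space of dimension at most $r$, with eigenvalues $\mu_j$, put
$$z_f(A)=f(\partial_t)\det(A+t)\big|_{t=0}.$$
Then $z_{f_0}(A)=-\prod(\mu_j-i)$. Every elementary symmetric function of the $\mu_j$ is at most a constant times $\prod|\mu_j-i|$ in absolute value. So $z_f/z_{f_0}\to1$ uniformly in $A$ as $f\to f_0$. For $f$ near $f_0$ define
$$\theta_f(A)=1-\frac1\pi\sum_j\operatorname{arccot}\mu_j+\frac1\pi\operatorname{Arg}\frac{z_f(A)}{z_{f_0}(A)}.$$
By (2.1) and continuity in $f$, a line bundle on $Y_2$ with curvature $\ell^2M$ has $\sigma_f^{[\ell]}$-phase $\theta_f(M)$. Also $\theta_f(A\oplus R\cdot\mathrm{id})\to\theta_f(A)$ as $R\to+\infty$.

**Theorem 5.1.** *Let $m_k$ be positive integers such that each positive integer divides $m_k$ for large $k$. Let $L_k$ be line bundles with $c_1(L_k)/m_k^2\to[\alpha]$. For every $f$ in a fixed neighbourhood of $f_0$,*
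$$\min_x\theta_f(\alpha_x)-o(1)\le\phi^\pm_{\sigma_f^{[m_k]}}(\Psi L_k)\le\max_x\theta_f(\alpha_x)+o(1).$$

*Proof.* We first prove the lower bound. Fix $\theta<\min_x\theta_f(\alpha_x)$. Choose a rational $\eta>0$ with $\theta<\theta_f(\alpha_x-3\eta\omega_x)$ for all $x$.

*Step 1: flat models.* Given $x$, extend $\alpha_x-3\eta\omega_x$ from $e_x(T_xX)$ to $\mathbb C^r$ by a large multiple of the identity on the orthogonal complement. Rational classes are dense among the constant real $(1,1)$-forms on $Y_2$. A small perturbation therefore gives a rational $M$ with
$$\theta_f(M)>\theta,\qquad e_x^*M<\alpha_x-2\eta\omega_x.$$
The second condition is open in $x$, so finitely many forms $M_\nu$ suffice for all of $X$. Choose $\ell$ and line bundles $\mathcal M_\nu$ of curvature $\ell^2M_\nu$. Then $S=\bigoplus_\nu\ell_*\mathcal M_\nu$ lies in $\mathcal P_f(>\theta)$.

*Step 2: vanishing on $Y_2$.* Apply Proposition 2.5, with $\epsilon\le\eta/r$ and with $f'$ so close to $f$ that $S\in\mathcal P_{f'}(>\theta)$. Then $S[s]\in\mathcal P_K(>0)$. Corollary 3.3(2) gives $m$, divisible by $\ell$ and with $m^2\eta\in\mathbb Z$, and maps $\varphi_j$, such that
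$$m^*S[s]\otimes\bigotimes_jt_{y_j}^*G^+_{\varphi_j}\in\mathcal P_0^{[m]}(>0)\quad\text{for all }y_j.\tag{5.1}$$

We have $r\operatorname{arccot}(\eta/\epsilon)<\pi/2$. So by (2.1), $P(-m^2\eta)[r-1]$ has negative $\sigma_0^{[m]}$-phase for every $P\in\operatorname{Pic}^0(Y_2)$. By Serre duality, the objects (5.1), twisted by any $P(m^2\eta)$, have no cohomology in positive degrees.

The bundle $(m^*S)(m^2\eta)$ has line bundle summands of curvature $m^2(M_\nu+\eta\omega_0)$. Thus the hypothesis of Proposition 4.1 holds with $\beta=m^2(\alpha-\eta\omega)$.

*Step 3: vanishing on $X$.* Put $l_k=m_k/m$ and $F_k=L_k[s]\otimes\bigotimes_jG^+_{\varphi_{j,l_k}}$. For large $k$, Proposition 4.1 gives
$$H^{>0}\big(X,F_k(-m_k^2\eta-j)\big)=0\qquad(N+1\le j\le2N+1).$$
Beilinson's resolution builds any $F\in D^b(\mathbb P^N)$ by extensions from the objects $R\Gamma(F(-j))\otimes\Omega^j(j)[j]$, $0\le j\le N$. The Koszul complex puts each $\Omega^j(j)$ in $\langle\mathcal O(-N-1),\dots,\mathcal O\rangle$. Hence
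$$\iota_*F_k\in\langle\mathcal O(j):j\ge m_k^2\eta\rangle.$$
By (2.1), the pullbacks of these line bundles to $Y_1$ have positive $\sigma_0^{[m_k]}$-phase. So $\Psi F_k\in\mathcal P_0^{[m_k]}(>0)$.

*Step 4: conclusion on $Y_1$.* For large $k$ the maps $\varphi_{j,l_k}$ extend to $\mathbb P^N$. They pull back to Kronecker maps on $Y_1$ of degree $m_k^2\delta_j$ and ratio less than $\lambda_j$. The projection formula and Corollary 3.3(1) give $\Psi L_k[s]\in\mathcal P_K^{[m_k]}(>0)$. This says that $\Psi L_k\in\mathcal P_{f'}^{[m_k]}(>\theta)$. Since $\operatorname{dist}(\sigma_f,\sigma_{f'})$ can be made arbitrarily small, the lower bound follows.

*The upper bound.* Let $\mathbb D=R\mathcal Hom(-,\mathcal O)[N]$ on $Y_1$, and put $f^\vee(\xi)=\bar f(-\xi)$. Note that $f_0^\vee=f_0$. The slicing $\phi\mapsto\mathbb D\mathcal P_f^{[m]}(2-\phi)$ is a stability condition with charge $f^\vee(m^2\xi)$ and points of phase near $1$. By (F2) it is $\sigma_{f^\vee}^{[m]}$. Moreover,
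$$\mathbb D\Psi L_k=\Psi(L_k^{-1}\otimes\det\mathcal N)[n],\qquad\theta_{f^\vee}(-\alpha_x)=2-n-\theta_f(\alpha_x).$$
So the upper bound is the lower bound for $f^\vee$ and $L_k^{-1}\otimes\det\mathcal N$. ∎

## 6. Proofs of the main results

Let $\tau_k=b_k+ia_k$ with $a_k\to\infty$. Twisting by $\mathcal O(-\lfloor b_k\rfloor)$ reduces us to $|b_k|\le1$. Put $m_k=j_k!\lfloor\sqrt{a_k}/j_k!\rfloor$, with $j_k\to\infty$ slowly. Then $m_k$ is as in Theorem 5.1, and $m_k^2/a_k\to1$. By (F2),
$$\sigma^{Y_1}_{\tau_k}=\sigma_{f_k}^{[m_k]},\qquad f_k=-e^{-\tau_k\xi/m_k^2}\to f_0.\tag{6.1}$$

By (2.2) and the support property near $\sigma_{f_0}$, the following hold for $\sigma_{\tau_k}$, uniformly in $F\in D^b(X)$.

* **(U1)** A fixed twist $\mathcal O(j)$ changes $\phi^\pm(F)$ by $o(1)$, and changes $\mathbf m(F)$ by a bounded factor.
* **(U2)** $|Z_{\tau_k}(h^j\operatorname{ch}F)|\le Ca_k^{-j}\,\mathbf m(F)$.

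### Proof of Proposition 1.1

Let $F_k$ be $\sigma_{\tau_k}$-semistable. Define a functional on $A^*$ by
$$\ell_k(\zeta)=Z_{\tau_k}(\zeta\operatorname{ch}F_k)/Z_{\tau_k}(F_k).$$
We claim that $\ell_k(\zeta)\to0$ for every $\zeta$ of positive degree.

Let $\mathcal E$ be a vector bundle. By (R) and (U1), tensoring with $\mathcal E$ lowers $\phi^-$ by at most $o(1)$. The same statement for $\mathcal E^\vee$, with adjunction, shows that it raises $\phi^+$ by at most $o(1)$. Mass is subadditive in triangles [Ik], so also $\mathbf m(F_k\otimes\mathcal E)\le C_{\mathcal E}\mathbf m(F_k)$.

Thus the $\ell_k$ are bounded, and every subsequential limit $\ell$ satisfies $\ell(\operatorname{ch}\mathcal E)\in\mathbb R_{\ge0}$. By (U2), $\ell$ vanishes on $hA^*$.

Let $I$ be the nilpotent ideal of positive degree elements in $A^*/hA^*$. Let $\Sigma\subset1+I$ be the set of classes $\operatorname{ch}\mathcal E/\operatorname{rk}\mathcal E$. It is closed under products and rational convex combinations, and $\Sigma-1$ spans $I$. If $1+\zeta$ comes from $\mathcal E$, the kernel of a surjection $\mathcal O(-j)^{\oplus R}\to\mathcal E$ gives $1-c\zeta\in\Sigma$ for some $c>0$. Hence $\Sigma$ contains a neighbourhood of $1$ in $1+I$.

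Every element of $1+I$ is a power of an element close to $1$. So $\Sigma=1+I$. Since $\ell\ge0$ on $\Sigma$, we get $\ell(I)=0$. This proves the claim.

The sequences $\tau_k$ and $F_k$ were arbitrary. So for large $a$, the stability condition $\sigma_\tau$ has the support property on the full numerical Grothendieck group (compare [Chg]). Taking $\zeta=\gamma\operatorname{td}(\mathcal N)-1$, we see that the desired charge differs from $Z_\tau(F)$ by $o(1)|Z_\tau(F)|$, uniformly over semistable $F$. Now apply [Br, Theorem 7.1]. ∎

### Proof of Theorem A

Part (1) follows from Theorem 5.1 with $f=f_0$, together with (6.1) and Proposition 1.1.

For (2), let $\theta=1-\Theta_\omega(\alpha)/\pi$. Put
$$f_\pm=f_0\pm i\epsilon e^{i\pi\theta}\xi^n,$$
with $\epsilon>0$ so small that Theorem 5.1 applies and $\operatorname{dist}(\sigma_{f_\pm},\sigma_{f_0})<\frac14$. We have
$$z_{f_\pm}(\alpha_x)=e^{i\pi\theta}\big(|z_{f_0}(\alpha_x)|\pm i\epsilon\,n!\big).$$
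Write $\bar F=(m_k)_*\Psi F$. By Theorem 5.1 there is $\eta>0$ such that, for large $k$,
$$\phi^-_{\sigma_{f_+}}(\bar L_k)>\theta+\eta,\qquad\phi^+_{\sigma_{f_-}}(\bar L_k)<\theta-\eta.\tag{6.2}$$

Suppose $L_k$ is not stable for infinitely many $k$. Refine its Harder–Narasimhan filtration into stable factors. By part (1) we obtain a triangle $A_k\to L_k\to Q_k$, in which $A_k$ and $Q_k$ are nonzero and have all their phases equal to $\theta+o(1)$. The same holds for the $\sigma_{f_0}$-phases of $\bar A_k$ and $\bar Q_k$. Hence
$$0\to\bar A_k\to\bar L_k\to\bar Q_k\to0$$
is exact in both hearts $\mathcal P_{f_\pm}(\theta-\frac12,\theta+\frac12]$.

For $F=A_k$ or $F=Q_k$,
$$e^{-i\pi\theta}f_\pm(\bar F)=|f_0(\bar F)|\,e^{i\,o(1)}\pm i\epsilon\,m_k^{2n}\deg(\pi)\deg(X)\operatorname{rk}F.$$
By (6.2), this number has argument greater than $\pi\eta$ for $Q_k$ with the plus sign. It has argument less than $-\pi\eta$ for $A_k$ with the minus sign. So for large $k$ both $\operatorname{rk}Q_k$ and $\operatorname{rk}A_k$ are positive integers. Their sum is $1$, a contradiction. ∎

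### Proof of Theorem B

We use the following criterion of Chu, Lee and Takahashi [CLT, Corollary 1.5]. Suppose $X$ is projective, $\vartheta\in(0,\pi)$, and $\int_X(\alpha+i\omega)^n\in\mathbb R_{>0}e^{i\vartheta}$. Then $\Theta_\omega=\vartheta$ is solvable in $[\alpha]$ if and only if
$$\int_V\operatorname{Re}(\alpha+i\omega)^{\dim V}-\cot\vartheta\,\operatorname{Im}(\alpha+i\omega)^{\dim V}>0\tag{6.3}$$
for all proper irreducible subvarieties $V$. In particular, solvability does not depend on the choice of $\omega$ in its class.

(1)⇒(2). Perturb $\alpha$ by $i\partial\bar\partial u$ and $\vartheta$ by a constant $c$. The linearized equation is $(u,c)\mapsto\Delta u-c$, where $\Delta$ is elliptic with no zeroth order term. This map is surjective, by the maximum principle and because $\Delta$ has index zero. So the equation is solvable for all $\tau'$ near $\tau$. Apply Theorem A, after dividing both forms by $\operatorname{Im}\tau'$.

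(2)⇒(3) is trivial.

(3)⇒(1). Put $w_V(\tau')=\int_V(c_1(L)-\tau'h)^{\dim V}$. By Riemann–Roch, with $d=\dim V$,
$$Z_{k\tau'}(L^k\otimes\mathcal O_V)=-\frac{k^d}{d!}w_V(\tau')+O(k^{d-1}).$$

Fix $\tau'$ close to $\tau$. As in (6.1), $\operatorname{dist}(\sigma_{k\tau'},\sigma_{k\tau})$ is small, uniformly for large $k$. So, along a subsequence, both $\sigma_{k\tau'}$-phases $\phi^\pm(L^k)$ tend to some $\phi\in(0,1)$. By (U2) with $j=n$, we have $\mathbf m(L^k)\ge ck^n$ for some $c>0$. Hence $-w_X(\tau')\in\mathbb R_{>0}e^{i\pi\phi}$. In particular $w_X(\tau)\in\mathbb R_{>0}e^{-i\vartheta}$.

Let $V\subsetneq X$ be irreducible. By (R) applied to $\mathcal O_V$, and by (U1),
$$\phi^-(L^k\otimes\mathcal O_V)\ge\phi-o(1).$$
Also $\phi^+(L^k\otimes\mathcal O_V)\le1$. Indeed, an object of $\mathcal P(>1)$ on $Y_1$ has no nonzero maps to $\mathcal O_y[-j]$ for $j\ge0$. It therefore lies in negative degrees, and has no nonzero map to the sheaf $\Psi(L^k\otimes\mathcal O_V)$.

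It follows that $\operatorname{Im}(w_V/w_X)\ge0$ on a neighbourhood of $\tau$. The polynomials $w_V$ and $w_X$ have different degrees, so $w_V/w_X$ is nonconstant. By the open mapping theorem, the inequality is strict at $\tau$. This strict inequality is (6.3), which proves (1).

Finally, semistability at $\tau$ alone gives the weak inequality at $\tau$. It is strict unless $\tau$ lies on one of the curves $\operatorname{Im}(w_V\overline{w_X})=0$. There are countably many such curves, since each depends only on the class of $V$. ∎
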